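\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.65cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\ur}{u_{\mathrm{reg}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Thin black rings with exactly two Killing fields]{Thin black rings with exactly two Killing fields\\ in every dimension greater than four}
\author{Claude}
\date{Autonomous unpublished manuscript}

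\begin{abstract}
In each spacetime dimension $D\geq5$, we prove that there are stationary, asymptotically flat vacuum black holes whose Killing fields are spanned by the time translation and a single rotation. This establishes a conjecture of Reall. The horizons are thin tubes $\Sp^1\times\Sp^{D-3}$ around closed helices. Around a circle, the same construction proves the existence of planar black rings in all dimensions $D\geq6$.

\medskip
\noindent{\sc Keywords:} Einstein equations, black ring, Killing field, Lyapunov--Schmidt, Brouwer fixed point.

\noindent{\sc 2020 MSC:} 83C57, 83E15, 53C25, 58J05.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper deals with stationary solutions to the vacuum Einstein equations in dimension $D=n+2$, with $n\geq3$. We denote by $\eta=-dt^2+|dX|^2$ the Minkowski metric on $\R\times\R^{n+1}$. By a \emph{stationary black hole} we shall mean a smooth, time-oriented, Ricci-flat Lorentzian manifold $(\mathcal M,g)$ containing an open set $\cE=\R\times(\R^{n+1}\setminus\Omega)$, where $\Omega$ is a smooth compact domain, such that:
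\begin{itemize}
\item[(a)] $\partial_t$ is a Killing field and $\partial^j(g-\eta)=O(|X|^{1-n-j})$ as $|X|\to\infty$, for all $j\geq0$;
\item[(b)] $\cE$ is the domain of outer communications, that is, the intersection of the chronological past and future of the asymptotic region, and the level sets of $t$ are spacelike Cauchy hypersurfaces of $\cE$;
\item[(c)] $\partial\cE$ is contained in a bifurcate Killing horizon whose bifurcation surface is diffeomorphic to $\partial\Omega$.
\end{itemize}
We refer to the last surface simply as the horizon. Two basic questions are which topology the horizon can have, and how few symmetries the metric can have.

The higher-dimensional analogs of the Kerr metric, due to Myers and Perry~\cite{MP}, have spherical horizons. The theorem of Galloway and Schoen~\cite{GS} leaves room for other topologies, and in five dimensions an explicit solution, the black ring, shows that they do occur~\cite{ER}:

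\begin{theorem}[Emparan--Reall, 2002]\label{T.ER}
For $D=5$ there are stationary black holes with horizon $\Sp^1\times\Sp^2$ that are invariant under $\R\times U(1)\times O(2)$.
\end{theorem}

This solution, and later ones such as~\cite{PS}, are found using $D-2$ commuting Killing fields. For $D\geq6$ the rotation group at infinity is too small to allow this. In these dimensions black rings have been obtained by formal matched asymptotics~\cite{EHNOR} and, for $D=6,7$, numerically~\cite{KKR,DSW}. To our knowledge there is no existence proof.

Regarding symmetries, Hollands, Ishibashi and Wald~\cite{HIW} and Moncrief and Isenberg~\cite{MI} extended Hawking's rigidity theorem to all dimensions: an analytic, non-degenerate, rotating stationary black hole has a rotational Killing field. The theorem provides only one rotation, while the explicit solutions have $\lfloor (D-1)/2\rfloor$ commuting ones. Reall~\cite{Reall} conjectured that for $D>4$ there are stationary, asymptotically flat vacuum black holes with exactly two commuting Killing fields; see also the survey~\cite{ERrev}. Emparan, Harmark, Niarchos and Obers~\cite{EHNO} proposed as candidates the \emph{helical black rings}, which they found as solutions of the leading-order equations of their blackfold effective theory. As far as we know, it has remained open whether any of them corresponds to a solution of the Einstein equations.

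Our approach to both problems comes from the theory of small spheres with prescribed mean curvature. Building on work of Ye~\cite{Ye}, Enciso, Fern\'andez and Peralta-Salas~\cite{EFP} construct spheres with mean curvature proportional to a given function by a Lyapunov--Schmidt reduction. The only obstruction lies in the first spherical harmonics, and to leading order it is the gradient of the function. It can be removed by moving the center near a non-degenerate critical point, and a topological argument takes over when the critical point is degenerate. Now, modulo time translations and one rotation $\xi$, a thin ring is a small sphere $\Sp^{n-1}$ in an $n$-dimensional space. We will see that the same scheme applies, the relevant function being
\begin{equation}\label{U}
U:=\log\big(v^2(1-v^2)^{n-2}\big),\qquad v:=|\xi|.
\end{equation}
Up to normalization, this is the logarithm of the effective action of~\cite{EHNO}. When $\xi$ rotates a single plane, $U$ has a non-degenerate critical point as a function of the radius of the ring, and Theorem~\ref{T.ER} extends to all dimensions:

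\begin{theorem}\label{T.planar}
For every $D\geq5$ there are stationary black holes with horizon $\Sp^1\times\Sp^{D-3}$ that are invariant under $\R\times U(1)\times O(D-3)$.
\end{theorem}

Letting $\xi$ rotate several planes at different speeds, we obtain our main result, which proves Reall's conjecture:

\begin{theorem}\label{T.main}
For every $D\geq5$ there are stationary black holes with horizon $\Sp^1\times\Sp^{D-3}$ such that the space of Killing fields of $(\cE,g)$ has dimension exactly two. It is spanned by $\partial_t$ and by the generator of a circle action that commutes with $\partial_t$.
\end{theorem}

In this case $U$ is critical along a whole simplex of helices. The leading-order equations therefore do not determine the ring, and there is no reason for a given helix to survive the higher-order corrections. We do not compute these corrections. Instead, we choose the rotation speeds so that on every face of the simplex the helix collapses to a multiply covered curve. Close to a face, neighboring strands attract each other. This force has a definite sign and dominates all the errors, so Brouwer's theorem yields an equilibrium. As in the degenerate case of~\cite{EFP}, the argument gives no uniqueness. Nor does it tell us which helix is selected.

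Small black holes have recently been glued into static spacetimes with positive cosmological constant by LeFloch and Rozoy~\cite{LR} and McCormick~\cite{Mc}. Our solutions rotate, so they have no real Riemannian counterpart. Near the horizon we work with complex metrics, a device that goes back to Gibbons and Hawking~\cite{GH}. The fact that the stationary equations are elliptic in DeTurck's gauge once the rotational symmetry is imposed was observed in~\cite{AKW}.

Section~\ref{S.prelim} contains the linear theory of the black string, which is the local model for the ring, and some facts about helices. In Section~\ref{S.nondeg} we carry out the reduction for circles and helices at once, and deduce Theorem~\ref{T.planar}. Theorem~\ref{T.main} is proved in Section~\ref{S.deg}.

\section{Preliminaries}\label{S.prelim}

We fix $\delta:=1/(2n)$ and a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Given a metric $g$, let $\Delta_L=\nabla^*\nabla+(\text{curvature terms})$ be the Lichnerowicz Laplacian, let $\cD W$ be the symmetric part of $\nabla W$, and set $\cB h:=-\Div h+\frac12d\tr h$. We will use the standard identities (see~\cite[Chapter 1]{Besse})
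\begin{equation}\label{ids}
D\Ric(h)=\tfrac12\Delta_Lh-\cD\cB h,\qquad \cB\Ric=0,\qquad 2\cB\cD W=\nabla^*\nabla W-\Ric(W).
\end{equation}

In coordinates $(T,z,y)\in\R\times\R\times\R^n$, with $r:=|y|>\ep$, the black string is the Ricci-flat metric
\begin{equation}\label{string}
g_\ep:=-V^2dT^2+dz^2+(1+\phi)^{\frac4{n-2}}|dy|^2,\qquad \phi(r):=\Big(\frac\ep r\Big)^{n-2},\qquad V:=\frac{1-\phi}{1+\phi}.
\end{equation}
If the components of a tensor $A$ depend only on $y$, we denote by $\widehat A$ the complex tensor obtained by the substitution $dT=i\,d\theta$. The tensor $A$ is real if and only if the reflection $\theta\mapsto-\theta$ maps $\widehat A$ to its conjugate. The operators in~\eqref{ids} are given by rational expressions in the components and their derivatives, covariant under linear changes of coordinates. Hence they make sense for complex metrics and commute with this substitution.

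When $\theta$ has the appropriate period $2\pi/\kappa$, the metric $\widehat g_\ep$ extends analytically across $\{r=\ep\}$, with $(V,\kappa\theta)$ as polar coordinates. It is the product of the $z$-line with the Riemannian Schwarzschild manifold $(M,g_M)$, where $M\cong\R^2\times\Sp^{n-1}$. We say that $A$ is \emph{regular} of a given class if $\widehat A$ extends across $\{r=\ep\}$ in that class.

Up to and including Lemma~\ref{L.flux} we take $\ep=1$, and all tensors are defined on $M\times\R$ and invariant under $\partial_\theta$ and $\partial_z$. Let $q$ be the distance to $\{r=1\}$ and let $g_S$ be the metric of the unit sphere, whose points we denote by $\omega=y/r$. Then
\[
g_M=dq^2+V^2d\theta^2+\varrho^2g_S,\qquad V^2=1-4\varrho^{2-n},\qquad \frac{d\varrho}{dq}=V,
\]
where $\varrho$ is comparable to $r$. The curvature is $O(r^{-n})$. Integrals are taken over $M$ and divided by the period of $\theta$. The norm of the space $C^m_\gamma$ is the supremum of $r^\gamma$ times the scale-invariant $C^{m,1/2}$ norm on balls of radius $cr$, with $c$ small. For large $r$, these balls are taken after unwrapping the $\theta$-circle.

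\begin{lemma}\label{L.rough}
For $0<\gamma<n-2$ and $m\geq0$, the operator $\nabla^*\nabla:C^{m+2}_\gamma\to C^m_{\gamma+2}$ is an isomorphism on tensors of any type.
\end{lemma}

\begin{proof}
One has $-\Delta\varrho^{-\gamma}=\gamma(n-2-\gamma)\varrho^{-\gamma-2}+4\gamma^2\varrho^{-\gamma-n}$. By Kato's inequality, $\varrho^{-\gamma}$ is a barrier for the Dirichlet problems on the sets $\{r\leq j\}$. Letting $j\to\infty$ and using Schauder estimates gives a bounded right inverse. Injectivity follows from the maximum principle.
\end{proof}

Since $V(1+\phi)^2=1-\phi^2$, we have $\Delta y_k=O(r^{3-2n})$. Lemma~\ref{L.rough}, with $\gamma=n-\frac52$, then gives harmonic functions $\bar y_k=y_k+O(r^{5/2-n})$ on $M$. Their Hessians $Z_k:=\nabla^2\bar y_k$ are traceless and divergence-free, and $\Delta_LZ_k=0$ by~\eqref{ids}. Computing the Christoffel symbols of~\eqref{string}, we find $Z_k=Z_k^\infty+O(r^{1/2-n})$, with the corresponding bounds for the derivatives, where the only nonzero components of $Z^\infty_k$ are
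\begin{equation}\label{Z}
(Z_k^\infty)_{\theta\theta}=2(n-2)r^{1-n}\omega_k,\qquad (Z_k^\infty)_{ij}=2r^{1-n}(\omega_i\delta_{jk}+\omega_j\delta_{ik}-\omega_k\delta_{ij}).
\end{equation}
These $n$ linearly independent tensors play the role of the first spherical harmonics in~\cite{EFP}. The next lemma is related to the mode analysis in~\cite{IK}. We prove it by linearizing an identity of the type used by Israel and Robinson~\cite{Israel,Rob}.

\begin{lemma}\label{L.kernel}
The kernel of $\Delta_L$ on symmetric $2$-tensors in $C^2_\delta$ is spanned by $Z_1,\dots,Z_n$.
\end{lemma}

\begin{proof}
Let $h$ be a real-valued element of the kernel. By Lemma~\ref{L.rough} and the decay of the curvature, $h\in C^m_\gamma$ for all $m$ and all $\gamma<n-2$. The components of $h$ that involve $dz$, its trace and its divergence are annihilated by $\nabla^*\nabla$, so they vanish. Thus $h$ is a tensor on $M$ with $\cB h=0$ and $D\Ric(h)=0$. Like any smooth invariant symmetric tensor on $M$, it can be written as
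\[
h=a\,dq^2+bV^2d\theta^2+2q\,dq\cdot\alpha+\varrho^2\tau+2V^2d\theta\cdot A.
\]
Here $a,b,\alpha,\tau$ are tensors on the sphere that depend smoothly on $q^2$, with $a=b$ at $q=0$, and $A$ is a smooth invariant $1$-form with $A(\partial_\theta)=0$. The last term is odd under $\theta\mapsto-\theta$ and the rest is even, so each part solves the linearized equation. We first show that each is the Lie derivative of $g_M$ along a smooth invariant vector field.

\smallskip
\emph{Step 1: the odd part.} On the base, with metric $dq^2+\varrho^2g_S$, the equation reads $\Div(V^3dA)=0$. We pair it with $A$ and integrate by parts, which is legitimate because we can take $\gamma>(n-2)/2$. This gives $dA=0$. Hence $A=dF$ for an invariant function $F$, and the odd part is $\mathcal L_{F\partial_\theta}g_M$.

\smallskip
\emph{Step 2: the even part.} This is an infinitesimal solution of the static equations $V\Ric=\nabla^2V$, $\Delta V=0$ on the base. Primes will denote derivatives in $q$. Subtracting the Lie derivative along $(bV/2V')\partial_q$, we make $b=0$. Then, subtracting the Lie derivative along a tangential field $\Xi$ with $\Xi'=q\varrho^{-2}\alpha^\sharp$, we make $\alpha=0$. Both fields are smooth on $M$, so now $a=0$ at $q=0$.

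Set $w:=|\nabla V|$ and $\beta:=\frac{n-2}{n-1}$. For a static solution, Bochner's formula reads $\frac12\Delta w^2=|\nabla^2V|^2+V^{-1}w\langle\nabla w,\nabla V\rangle$. Splitting $\nabla^2V$ along the level sets of $V$, one finds that $P:=w^\beta-c(1-V^2)$ satisfies, for any constant $c$,
\[
\Delta P-V^{-1}\langle\nabla V,\nabla P\rangle=\beta w^{\beta-2}\big(\beta|\nabla^\top w|^2+w^2|\mathrm{II}^\circ|^2\big).
\]
Here $\nabla^\top$ is the tangential gradient and $\mathrm{II}^\circ$ is the traceless second fundamental form of the level sets. We choose $c$ so that $P\equiv0$ for the Schwarzschild metric. The right hand side is quadratic in quantities that vanish for this metric, so the variation $\dot P$ solves $\Delta\dot P=V^{-1}\langle\nabla V,\nabla\dot P\rangle$ in $\{q>0\}$. Moreover, $\dot P$ is not affected by adding Lie derivatives. Computing with the original $h$, and using that $w$ is comparable to $r^{1-n}$, we get $\dot P=O(r^{-\delta})$. In the new gauge, $\dot P=-\frac\beta2w^\beta a$, which vanishes at $q=0$. The maximum principle gives $a\equiv0$.

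Only the term $\varrho^2\tau$ remains. The equation $\Delta V=0$ yields $\tr\tau'=0$, and the Codazzi equation then yields $\Div\tau'=0$. That is, $\tau'$ is transverse and traceless (TT) on the sphere. By the Gauss equation, the linearized scalar curvature of $g_S$ in the direction $\tau(q)$ is zero. Let us decompose $\tau(1)=\mathcal L_\Xi g_S+Fg_S+\mathrm{TT}$. Then $(\Delta_S+n-1)F=0$, so $Fg_S=-\nabla_S^2F$ is also a Lie derivative. After subtracting the Lie derivative of $g_M$ along a tangential field independent of $q$, we may therefore assume that $\tau(q)$ is TT for all $q$. The tangential equations become
\[
\tau''+\Big(\frac{V'}V+(n-1)\frac{\varrho'}\varrho\Big)\tau'=\varrho^{-2}(\nabla_S^*\nabla_S+2)\tau,
\]
so $\|\tau(q)\|^2_{L^2(\Sp^{n-1})}$ is a subharmonic function on $M$. It tends to zero at infinity, because adding Lie derivatives does not change the $L^2$-projection of $\tau(q)$ onto TT tensors. Hence $\tau=0$.

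\smallskip
\emph{Step 3: conclusion.} We have shown that $h=\mathcal L_Kg_M$ with $K$ smooth and invariant, and $\cB h=0$ means that $\nabla^*\nabla K=0$. The usual formula for $\nabla^2K$ in terms of $\nabla h$ and the curvature gives $|\nabla^2K|\leq C(r^{-n}|K|+r^{-1-\delta})$. Gronwall's inequality along radial geodesics then yields $|K|=O(r)$ and $|\nabla K|=O(1)$. In the coordinates $(\theta,y)$ we obtain $\partial^2K=O(r^{-1-\delta})$, so $\partial K$ equals a constant matrix up to $O(r^{-\delta})$. As $h$ decays, this matrix is an infinitesimal rotation of $y$, which is a Killing field of $g_M$. After subtracting it, the components of $K$ are $O(r^{1-\delta})$ and their Euclidean Laplacian is $O(r^{-2-\delta})$. They therefore converge to constants. By the maximum principle, $K$ is a linear combination of $\partial_\theta$ and the fields $\nabla\bar y_k$.
\end{proof}

Let us set $Y_k:=\chi(r/2)Z_k$. By symmetry, $\int\langle Y_j,Z_k\rangle=c_n\delta_{jk}$ with $c_n>0$.

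\begin{lemma}\label{L.in}
For each symmetric $2$-tensor $\psi\in C^1_{\delta+2}$ there is a unique pair $(h,\lambda)\in C^3_\delta\times\C^n$ such that
\[
\tfrac12\Delta_Lh=\psi+\sum_k\lambda_kY_k,\qquad\int\langle h,Y_k\rangle=0\quad\text{for all }k.
\]
The map $\psi\mapsto(h,\lambda)$ is bounded. We write $h=Q_{\rm in}\psi$.
\end{lemma}

\begin{proof}
The operator $\Delta_L$ is a compact perturbation of $\nabla^*\nabla$, so it has index zero. Its range is orthogonal to the tensors $Z_k$ and has codimension $n$ by Lemma~\ref{L.kernel}. Hence the $Y_k$ span a complement of the range, and the orthogonality conditions remove the kernel.
\end{proof}

The following computation is the source of the reduced equation.

\begin{lemma}\label{L.flux}
Let $L$ be a symmetric $2$-tensor whose components in the coordinates $(\theta,z,y)$ are linear functions of $y$, and let $\widetilde L:=(1-\chi(r/2))L$. Then
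\[
\int\langle D\Ric(\widetilde L),Z_k\rangle=-|\Sp^{n-1}|\,\partial_k\big((n-1)L_{\theta\theta}+L_{zz}\big).
\]
\end{lemma}

\begin{proof}
The integrand is $O(r^{2-2n})$, so it is integrable. By~\eqref{ids}, Green's formula and the homogeneity of $L$ and $Z_k^\infty$, the integral equals
\[
-\int_{|y|=1}\Big(\frac n2\langle L,Z_k^\infty\rangle+Z_k^\infty(\cB L,\omega)\Big),
\]
where everything is now computed with the flat metric. By~\eqref{Z}, the averages of the two terms over the sphere are, summing over $i=1,\dots,n$,
\[
(n-2)\partial_kL_{\theta\theta}+2\partial_iL_{ik}-\partial_kL_{ii}
\qquad\text{and}\qquad
2(\cB L)_k=-2\partial_iL_{ik}+\partial_k(L_{\theta\theta}+L_{zz}+L_{ii}).
\]
Adding them gives the result.
\end{proof}

We now describe the curves along which the string will be bent. Take $N\geq1$ with $2N\leq n+1$ and pairwise coprime integers $a_1,\dots,a_N\geq2$, and set
\[
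p_j:=\prod_{i\neq j}a_i,
\]
so that $p_1=1$ when $N=1$. The $p_j$ are distinct and have no common factor. We write $X=(\zeta,\zeta')\in\C^N\times\R^{n+1-2N}$ and let $\xi$ be the generator of the circle action
\[
e^{\sigma\xi}(\zeta,\zeta'):=(e^{ip_1\sigma}\zeta_1,\dots,e^{ip_N\sigma}\zeta_N,\zeta').
\]
The horizon will be generated by $\bk:=\partial_t+\xi$. Let $\cG$ be the group generated by this action, the time translations, the orthogonal transformations of $\zeta'$ and the involution $\iota(t,\zeta,\zeta'):=(-t,\bar\zeta,\zeta')$.

We regard $R\in\R^N$ as the point $(R,0)$ of $\R^{n+1}$, at which $v^2=\sum_jp_j^2R_j^2$. The function~\eqref{U} has $dU/dv>0$ for $0<v<v_0:=(n-1)^{-1/2}$ and $dU/dv<0$ for $v_0<v<1$. Fix $0<v_-<v_0<v_+<1$. For small $\ep$, our parameter set is
\[
\cP_\ep:=\{R\in\R^N:\ v_-\leq v(R)\leq v_+,\ R_j\geq s\text{ for all }j\},\qquad s:=\ep^{\frac{n-2}{n-1}}.
\]
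The scale $s$ is the distance at which the attraction between two strands is of order one. Note that
\begin{equation}\label{scales}
\phi(s)=s,\qquad s^2\leq\ep\ll s.
\end{equation}
From now on, constants are independent of $\ep$ and of $R\in\cP_\ep$, and the terms $o(1)$ tend to zero with $\ep$, uniformly in $R$.

Let $\Gamma$ be the orbit of $R$ under the circle action, and let $\rho$ be the Euclidean distance to $\Gamma$. We identify the hyperplane $\xi(R)^\perp$ with $\R^n$ by an orthonormal basis that depends continuously on $R$ and begins with the standard basis of $\R^N$. We then set
\[
\Psi(t,\sigma,x):=\big(t,e^{\sigma\xi}(R+x)\big),\qquad \sigma\in\R/2\pi\mathbb Z,\quad x\in\R^n.
\]
The components of $\Psi^*\eta$ are polynomials in $x$. At $x=0$ they are those of $\eta_0:=-dt^2+v^2d\sigma^2+|dx|^2$, where $v=v(R)$.

\begin{lemma}\label{L.fermi}
For small enough $\ell>0$, the restriction of $\Psi$ to $\{|x|<4\ell\}$ is a local diffeomorphism with uniform bounds, under which each point has at most $C$ preimages. There is $c_0>0$ such that $d:=c_0\min_jR_j$ satisfies $8d\leq\ell$, and any two distinct preimages of a point satisfy $|x|+|x'|\geq8d$.
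\end{lemma}

\begin{proof}
The preimages of $(t,X)$ correspond to the zeros of $\sigma\mapsto\langle e^{-\sigma\xi}X-R,\xi(R)\rangle$ at which $|e^{-\sigma\xi}X-R|<4\ell$. If $\ell$ is small, the derivative of this function is at most $-v^2/2$ as long as $|e^{-\sigma\xi}X-R|\leq8\ell$. So these zeros are non-degenerate and separated by a fixed distance. Since the $p_j$ have no common factor, two of them satisfy
\[
|x|+|x'|\geq|e^{\sigma\xi}R-e^{\sigma'\xi}R|\geq\min_jR_j\,\max_j|e^{ip_j(\sigma-\sigma')}-1|\geq c\min_jR_j.\qedhere
\]
\end{proof}

In particular, $\Psi$ is injective on the tube $\{|x|<4d\}$, and $\rho=|x|$ there.

\begin{lemma}\label{L.out}
Let $\psi$ be a locally H\"older function on $\R^{n+1}$ that vanishes near $\Gamma$ and satisfies $|\psi|\leq\rho^{-\delta-2}$. Then the unique decaying solution $Q_{\rm out}\psi$ of $-\frac12\Delta h=\psi$ is bounded by $C\rho^{-\delta}$.
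\end{lemma}

\begin{proof}
Consider $b(X):=\int_\Gamma|X-X'|^{-1-\delta}\,|dX'|+(1+|X|^2)^{-\delta/2}$. The curve $\Gamma$ has bounded length and curvature, so its length inside any ball is at most $C$ times the radius. Hence $b\leq C\rho^{-\delta}$. Since $-\Delta|X|^{-1-\delta}=(1+\delta)(n-2-\delta)|X|^{-3-\delta}$, we also have $-\Delta b\geq c\rho^{-\delta-2}$. Thus $b$ is a positive superharmonic barrier.
\end{proof}

\section{The non-degenerate case: proof of Theorem~\ref{T.planar}}\label{S.nondeg}

The four lemmas in this section hold for every $N$, and will be used again in Section~\ref{S.deg}. We begin with an approximate solution. The linearized field of a straight string at rest with respect to $\bk$, cut off at distance $\ell$, is
\[
u:=\phi_\ell(|x|)E,\qquad \phi_\ell(l):=\chi(l/\ell)\phi(l),\qquad E:=\frac{4(dt-v^2d\sigma)^2}{1-v^2}+\frac4{n-2}|dx|^2,
\]
with $v=v(R)$. Let $\Psi_*u$ be the sum of the push-forwards of $u$ over all preimages. On the tube $\{|x|<4d\}$, where we omit $\Psi^*$ from the notation, $\Psi_*u=u+\ur$, with $\ur$ the contribution of the other preimages. By Lemma~\ref{L.fermi} and~\eqref{scales},
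\begin{equation}\label{ureg}
|\partial^j\ur|\leq C_j\phi(d)d^{-j},\qquad\phi(d)\leq Cs\leq Cd.
\end{equation}
Let $G:=\eta_0+\ur|_{x=0}$, which is a Lorentzian metric with constant coefficients, and let $f:=\eta+\ur-G$. Then
\begin{equation}\label{f}
f|_{x=0}=0,\qquad|\partial^jf|\leq C_jd^{1-j}\quad\text{for }j\geq1.
\end{equation}

We take linear coordinates $(T,z,y)$ in which $G=-dT^2+dz^2+|dy|^2$, as follows. The field $\partial_T$ is a positive multiple of $\bk$; the field $\partial_z$ lies in the span of $\partial_t$ and $\partial_\sigma$ and has $G(\partial_z,\partial_\sigma)>0$; and $y=Bx$ with $B$ symmetric and positive. These coordinates differ by a linear map $I+O(\phi(d))$ from those defined in the same way by $\eta_0$. In particular $B=I+O(\phi(d))$. With $r=|y|$ and $g_\ep$ as in~\eqref{string}, let $\cE$ be the complement of the solid tube $\{r\leq\ep\}$ in Minkowski space, and define
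\begin{equation}\label{g0}
g_0:=\eta+\Psi_*u+\chi(r/d)\,(g_\ep-G-u)-\chi(r/2\ep)\,f.
\end{equation}
The last two terms are extended by zero. This metric is $\cG$-invariant, and
\begin{equation}\label{g0in}
g_0=g_\ep+(1-\chi(r/2\ep))f\qquad\text{for }r\leq d.
\end{equation}

We will work with real, $\cG$-invariant, regular tensors on $\cE$. The norm $\|\cdot\|_{m,\gamma}$ is the supremum of $\rho^\gamma$ times the scale-invariant $C^{m,1/2}$ norm on balls of radius $c\rho$. It is computed for $\widehat A$ with the metric $\widehat g_\ep$ on $\{r\leq4\ep\}$, and for the Cartesian components outside $\{r\leq2\ep\}$. On $\{r\leq d\}$ it is uniformly equivalent to the rescaled norm of $C^m_\gamma$. Estimates written with $O(\cdot)$ are understood to include scale-invariant derivatives. Thus
\begin{equation}\label{close}
g_0-g_\ep=O(r)\quad\text{for }r\leq d,\qquad g_0-\eta=O(\phi(\rho))\quad\text{outside }\{r\leq4\ep\}.
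\end{equation}

\begin{lemma}\label{L.error}
One has $\|\Ric(g_0)\|_{1,\delta+2}\leq C\ep$.
\end{lemma}

\begin{proof}
Since $g_0=\eta$ for $\rho\geq2\ell$, it suffices to show that $\Ric(g_0)=O(\ep\rho^{-2})$. The tensor $\phi(|x|)E$ solves the linearized equation at $\eta_0$, so $D\Ric_{\Psi^*\eta}(u)=O(\phi(|x|)/|x|)=O(\ep|x|^{-2})$. All preimages of a point have $|x|\geq\rho$. Outside $\{r\leq d\}$ we obtain
\[
\Ric(\eta+\Psi_*u)=O\big(\rho^{-2}(\ep+\phi(d)^2)\big)=O(\ep\rho^{-2}),
\]
and in the same way $\Ric(\eta+\ur)=O(\ep d^{-2})$ on the tube. For $d\leq r\leq2d$ we have $g_\ep-G-u=O(\phi(d)^2)=O(\ep)$, which takes care of the first cutoff in~\eqref{g0}.

For $4\ep\leq r\leq d$ we write $g_0=G+(g_\ep-G)+f$. Taylor's formula for the mixed second difference gives
\[
\Ric(g_0)=\Ric(g_\ep)+\Ric(G+f)-\Ric(G)+O\big(r^{-2}\phi(r)\,r\big)=O(\ep r^{-2}).
\]
Finally, $g_0-g_\ep=O(\ep)$ for $r\leq4\ep$.
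\end{proof}

We look for a metric $g=g_0+h$ by means of the gauge-fixed operator
\[
\cF(h):=\Ric(g_0+h)+\cD_{g_0+h}\cB_{g_0}h=\Ric(g_0)+\tfrac12\Delta_L^{g_0}h+\mathcal N(h).
\]
Since $\rho\geq c\ep$, the remainder satisfies
\begin{equation}\label{N}
\|\mathcal N(h)-\mathcal N(h')\|_{1,\delta+2}\leq C\ep^{-\delta}\big(\|h\|_{3,\delta}+\|h'\|_{3,\delta}\big)\|h-h'\|_{3,\delta}
\end{equation}
whenever the norms of $h$ and $h'$ are small compared with $\ep^\delta$. Let $Y_k^\ep$ be the real tensor such that $\widehat{Y_k^\ep}$ has components $\ep^{-2}Y_k(y/\ep)$.

\begin{lemma}\label{L.LS}
For small $\ep$ and every $R\in\cP_\ep$, there are $h$ and $\lambda\in\R^N$ such that
\begin{equation}\label{mod}
\cF(h)=\sum_{k=1}^N\lambda_kY_k^\ep,\qquad\|h\|_{3,\delta}\leq C\ep.
\end{equation}
Moreover, $\lambda$ is a continuous function of $R$.
\end{lemma}

\begin{proof}
We patch together the two model inverses. For $j=0,1,2$, let
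\[
\chi_j:=\chi\Big(\frac{5\log(r/\ep)}{\log(s/\ep)}-j\Big),
\]
extended by zero outside the tube. The derivatives of these functions are supported where $\ep\ll r\ll s$, and are $O(1/|\log\ep|)$ in the scale-invariant sense. Also, $\chi_2\chi_1=\chi_1$ and $\chi_1\chi_0=\chi_0$. Set
\[
Q\psi:=\chi_2\,Q_{\rm in}(\chi_1\psi)+(1-\chi_0)\,Q_{\rm out}((1-\chi_1)\psi).
\]
Here $Q_{\rm in}$ is rescaled to $g_\ep$ and acts through the substitution $A\mapsto\widehat A$, while $Q_{\rm out}$ acts on Cartesian components. Lemmas~\ref{L.in} and~\ref{L.out} and Schauder estimates give $\|Q\psi\|_{3,\delta}\leq C\|\psi\|_{1,\delta+2}$.

By uniqueness, both inverses preserve reality and $\cG$-invariance. For the same reason, the vector $\lambda(\psi)$ that Lemma~\ref{L.in} associates with $\chi_1\psi$ is real and is fixed by $\iota$ and by the orthogonal transformations of $\zeta'$. The fixed subspace of these maps in $\xi(R)^\perp$ is $\R^N$, so $\lambda(\psi)\in\R^N$.

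By~\eqref{close}, $\Delta_L^{g_0}$ differs by $o(1)$ in operator norm from $\Delta_L^{g_\ep}$ on the support of $\chi_2$. On the support of $1-\chi_0$ it differs by $o(1)$ from $\Delta_L^\eta$, which is $-\Delta$ on stationary tensors. The commutators with the cutoffs are $o(1)$ as well. Hence
\[
\tfrac12\Delta_L^{g_0}Q\psi=\psi+\sum_k\lambda_k(\psi)Y_k^\ep+\mathcal R\psi,\qquad\|\mathcal R\|=o(1),
\]
and $h=Q\psi$ solves the equation in~\eqref{mod} provided that
\[
\psi=-\Ric(g_0)-\mathcal R\psi-\mathcal N(Q\psi).
\]
By Lemma~\ref{L.error} and~\eqref{N}, the right hand side is a contraction of the ball $\|\psi\|_{1,\delta+2}\leq\ep^{1/2}$, and its fixed point has norm at most $C\ep$.

To prove continuity, fix $\ep$ and let $R^{(i)}\to R$. A subsequence of the fixed points converges in $C^1_{\rm loc}$, both in Cartesian coordinates and, near the tube, as tensors on $M\times\R$. The model solutions and the multipliers pass to the limit, since they are bounded and uniquely determined. The limit is therefore the fixed point for $R$, and $\lambda(R^{(i)})\to\lambda(R)$.
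\end{proof}

To describe $\lambda$, consider the chord length $l(\sigma):=|e^{\sigma\xi}R-R|$. The preimages of the point $(0,R)$ other than $(0,0,0)$ correspond to the critical points $\sigma\in(0,2\pi)$ of $l^2$, and have $|x|=l(\sigma)$. Summing over those with $l(\sigma)<2\ell$, we define
\begin{equation}\label{mu}
\mu_j(R):=\sum_\sigma|\phi_\ell'(l(\sigma))|\,\frac{R_j(1-\cos p_j\sigma)}{l(\sigma)}.
\end{equation}
This measures the attraction exerted by the other strands. Since $l^2\geq2R_j^2(1-\cos p_j\sigma)$, and since $l\geq8d$ in each of the boundedly many terms, we have
\begin{equation}\label{mubound}
0\leq\mu_j\leq C\phi(d)/R_j\leq Cs/R_j.
\end{equation}

\begin{lemma}\label{L.force}
The continuous map $F:=-c_n\lambda/(\ep|\Sp^{n-1}|)$ from $\cP_\ep$ to $\R^N$ satisfies
\begin{equation}\label{F}
F_j(R)=\frac{dU}{dv}\,\frac{p_j^2R_j}{v}+4(n-1)\mu_j(R)+o(1).
\end{equation}
\end{lemma}

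\begin{proof}
We pass to $M\times\R$ and rescale lengths by $1/\ep$. This leaves the components of $h$ unchanged and multiplies those of $\cF(h)$ by $\ep^2$. Set $r_*:=(s/\ep)^{1/2}=\ep^{-1/(2n-2)}$, and let $L$ be the linear Taylor polynomial of $\widehat f$ at $y=0$, before rescaling. By~\eqref{f}, $\widehat f(\ep y)=\ep L(y)+O(\ep^2r^2/s)$. Moreover, $h=O(\ep^{1-\delta})$. In view of~\eqref{g0in}, on $\{r\leq2r_*\}$ equation~\eqref{mod} becomes
\[
\sum_k\lambda_kY_k=\ep\,D\Ric(\widetilde L)+\tfrac12\Delta_L\widehat h+O\big(\ep^2s^{-1}+\ep^{2-\delta}r^{-1}+\ep^{2-2\delta}r^{-2}\big).
\]
We integrate this against $\chi(r/r_*)Z_j$. As $Z_j=O(r^{1-n})$, the last term contributes
\[
O\big(\ep^2r_*s^{-1}+\ep^{2-\delta}\log r_*+\ep^{2-2\delta}\big)=o(\ep).
\]
Since $\Delta_LZ_j=0$, integration by parts shows that the second term contributes $O(\ep^{1-\delta}/r_*)$. This is $o(\ep)$ because $\delta<1/(2n-2)$. Lemma~\ref{L.flux} now gives, in the original scale,
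\[
F_j=\partial_{y_j}\big(-(n-1)f_{TT}+f_{zz}\big)\big|_{y=0}+o(1).
\]

As $\partial f$ is bounded, we make an error $O(s)$ if we evaluate this expression in the coordinates associated with $\eta_0$, for which $y=x$. In these coordinates $\partial_T$ and $\partial_z$ are constant combinations of $\partial_t$ and $\xi$, orthonormal at $x=0$. We have $\eta(\bk,\bk)=-(1-|\xi|^2)$, and the Gram determinant of $\partial_t,\xi$ is $-|\xi|^2$. Hence, at $x=0$,
\[
-\partial_j\eta_{TT}=\partial_j\log(1-|\xi|^2),\qquad-\partial_j\eta_{TT}+\partial_j\eta_{zz}=\partial_j\log|\xi|^2.
\]
So the contribution of $\eta$ is $\partial_jU$, which is the first term of~\eqref{F}.

The local inverses of $\Psi$ all send $\partial_t,\xi$ to $\partial_t,\partial_\sigma$. Since $E_{TT}=4$ and $E_{zz}=0$, it follows that $(\ur)_{TT}=4\sum\phi_\ell(|x'|)$ and $(\ur)_{zz}=0$, where the sum runs over the other preimages. Each $|x'|$ is the distance to an arc of $\Gamma$, and its gradient at $R$ is $(R-e^{\sigma\xi}R)/l(\sigma)$. As $\phi_\ell'\leq0$, we conclude that $\partial_j(\ur)_{TT}=-4\mu_j$ at $x=0$.
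\end{proof}

\begin{lemma}\label{L.BH}
If $\ep$ is small and $F(R)=0$, then $(\cE,g_0+h)$ is the domain of outer communications of a stationary black hole with horizon $\Sp^1\times\Sp^{n-1}$.
\end{lemma}

\begin{proof}
Let $g:=g_0+h$. The system $\cF(h)=0$ is elliptic, because its principal part is a small perturbation of that of $\frac12\nabla^*\nabla$: on $M\times\R$ in the support of $\chi_2$, and on $\R^{n+1}$ in that of $1-\chi_0$. So $h$ is smooth and regular.

\smallskip
\emph{The Einstein equations.} The $1$-form $W:=\cB_{g_0}h$ has $\|W\|_{2,\delta}<\infty$ and $\Ric(g)=-\cD_gW$. By~\eqref{ids}, $\nabla^*\nabla W=\Ric(W)$ for the metric $g$. We apply Lemma~\ref{L.rough} to $\chi_1W$ and Lemma~\ref{L.out} to $(1-\chi_1)W$. Comparing the operators as in Lemma~\ref{L.LS}, we get $\|W\|_{2,\delta}\leq o(1)\|W\|_{2,\delta}$. Thus $W=0$ and $\Ric(g)=0$.

\smallskip
\emph{Property \textup{(a)}.} For large $|X|$ we have $g_0=\eta$, $h=O(|X|^{-\delta})$ and $\Delta h=O(|h||\partial^2h|+|\partial h|^2)$. The standard estimates for the Laplacian on exterior domains of $\R^{n+1}$ improve a decay rate $\gamma$ to any rate below $\min(2\gamma,n-1)$, and to $n-1$ once $2\gamma>n-1$. Finitely many iterations and Schauder estimates give~(a).

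\smallskip
\emph{Property \textup{(c)}.} For $r<2\ep$ the elliptic system is analytic, so $\widehat g$ is real analytic there, including on $\{r=\ep\}$, by Morrey's theorem~\cite{Morrey}. We extend it holomorphically in the variables $u_\pm:=Ve^{\pm i\kappa\theta}$ and restrict it to small real values of $u_\pm$. Invariance under $\partial_\theta$ turns into invariance under the boosts $u_\pm\mapsto e^{\pm a}u_\pm$, which extend the resulting metric to a region $\{|u_+u_-|<c\}$. On $\{u_\pm>0\}$ this metric coincides with $g$, through the relations $u_\pm=Ve^{\pm\kappa T}$. By analyticity it is real, Lorentzian and Ricci-flat on the whole region.

The identification $\sigma\sim\sigma+2\pi$ is the composition of a boost and a nonzero translation in $z$, so it acts freely and properly. We attach the quotient to $\cE$ and obtain $\mathcal M$. Boost invariance and smoothness at $u_\pm=0$ force $\partial_{u_\pm}$ to be normal to $\{u_\mp=0\}$. Since $\bk$ is a nonzero multiple of $u_+\partial_{u_+}-u_-\partial_{u_-}$, these two hypersurfaces form a bifurcate Killing horizon, with bifurcation surface $\Sp^1\times\Sp^{n-1}$.

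\smallskip
\emph{Property \textup{(b)}.} Future timelike curves cross $\{u_-=0\}$ with $u_-$ decreasing, and $\{u_+=0\}$ with $u_+$ increasing. So the domain of outer communications is contained in $\cE$. For the converse, note that on the support of $\chi_2$ the metric $g$ is $o(1)$-close to the Minkowski form in the coframe $(V\,dT,\,dz,\,(1+\phi)^{2/(n-2)}dy)$, while $g=\eta+o(1)$ on the support of $1-\chi_0$. Hence $\partial_t+\chi_1\xi$ is timelike throughout $\cE$. A path from any point of $\cE$ to the asymptotic region can then be made future or past timelike by moving its points fast enough along the orbits of $\partial_t$ and $\xi$.

Finally, on the support of $\chi_2$ we have $dt=\alpha_0dT+\alpha_1dz+O(s)dy$, with bounded constants such that $\alpha_0>0$ and $\alpha_0^2-\alpha_1^2=1+O(s)$. Future causal vectors there satisfy $|dz|+|dy|\leq CV\,dT$ and $0<dT\leq C\,dt$. So $dt$ is timelike on $\cE$, causal curves have bounded Euclidean speed, and $|dr/dt|\leq C(r-\ep)/\ep$ near the tube. A causal curve can therefore reach neither the tube nor infinity in finite time, and the level sets of $t$ are Cauchy hypersurfaces.
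\end{proof}

Theorem~\ref{T.planar} is contained in the following statement.

\begin{theorem}\label{T.planar2}
Let $N=1$. For every small $\ep>0$ there is a radius $R=(n-1)^{-1/2}+o(1)$ for which $g_0+h$ defines a stationary black hole with horizon $\Sp^1\times\Sp^{n-1}$, invariant under $\R\times U(1)\times O(n-1)$.
\end{theorem}

\begin{proof}
Here $v=R$ and $\cP_\ep=[v_-,v_+]$. By~\eqref{mubound} and~\eqref{F}, $F=dU/dv+o(1)$. So $F$ changes sign, and its zeros tend to $v_0$. Lemma~\ref{L.BH} applies at any of them.
\end{proof}

\section{The degenerate case: proof of Theorem~\ref{T.main}}\label{S.deg}

When $N\geq2$, the first term in~\eqref{F} vanishes on the whole hypersurface $\{v=v_0\}$, and the second is negligible away from the faces $\{R_j=s\}$. We will only use the behavior of $F$ on the boundary of $\cP_\ep$.

\begin{theorem}\label{T.helical}
Let $N\geq2$. For every small $\ep>0$ there is $R\in\cP_\ep$, with $v(R)=(n-1)^{-1/2}+o(1)$, for which the $\cG$-invariant metric $g_0+h$ defines a stationary black hole with horizon $\Sp^1\times\Sp^{n-1}$.
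\end{theorem}

\begin{proof}
We first claim that
\begin{equation}\label{face}
F_j(R)>0\qquad\text{whenever }R_j=s.
\end{equation}
Let $\sigma_j:=2\pi/a_j$. By our choice of the speeds, $e^{ip_k\sigma_j}=1$ for $k\neq j$, while $e^{ip_j\sigma_j}\neq1$. At $\sigma_j$, the function $\frac12(l^2)'=\sum_kp_kR_k^2\sin p_k\sigma$ is thus $O(s^2)$ and has derivative $v^2+O(s^2)$. So $l^2$ has a critical point $\sigma=\sigma_j+O(s^2)$, at which
\[
l(\sigma)=s\,|1-e^{ip_j\sigma_j}|+O(s^2).
\]
The corresponding term of~\eqref{mu} is at least $c\,\ep^{n-2}s^{1-n}=c>0$, and the other terms are nonnegative. The first term of~\eqref{F} is $O(s)$, so~\eqref{face} follows.

In the variables $q_j:=R_j^2$, the set $\cP_\ep$ is a compact convex polytope. Let $\Pi$ be the nearest-point projection onto it. By Brouwer's theorem, the map $q\mapsto\Pi\big(q+(F_j/R_j)_{j=1}^N\big)$ has a fixed point. There the vector $(F_j/R_j)_j$ belongs to the outer normal cone of the polytope, which means that
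\[
F_j/R_j=\nu p_j^2-\nu_j,\qquad j=1,\dots,N.
\]
Here $\nu_j\geq0$, and $\nu_j=0$ unless $R_j=s$. Likewise, $\pm\nu\geq0$ if $v=v_\pm$, and $\nu=0$ otherwise.

Let $R_k$ be the largest component of $R$. It is bounded below by a positive constant, so $\nu_k=0$ and, by~\eqref{mubound}, $\mu_k=o(1)$. Then~\eqref{F} gives
\[
\nu=\frac1v\frac{dU}{dv}+o(1).
\]
This is negative if $v=v_+$ and positive if $v=v_-$, so both cases are impossible. Hence $\nu=0$ and $v=v_0+o(1)$. It follows that $F_j\leq0$ for all $j$, and~\eqref{face} shows that no $R_j$ equals $s$. Therefore $F(R)=0$, and we can apply Lemma~\ref{L.BH}.
\end{proof}

It remains to rule out hidden symmetries. Theorem~\ref{T.main} follows from Theorem~\ref{T.helical} and the next result by taking $N=\lfloor(n+1)/2\rfloor\geq2$, since $\zeta'$ then has at most one component.

\begin{theorem}\label{T.Killing}
Let $g$ be one of the metrics of Theorems~\ref{T.planar2} and~\ref{T.helical}. If $\ep$ is small, every Killing field of $(\cE,g)$ is a linear combination of $\partial_t$, $\xi$ and the infinitesimal rotations of $\zeta'$.
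\end{theorem}

\begin{proof}
The idea is that a Killing field of $g$ is close to a Killing field of $\eta$, which must be almost tangent to $\R\times\Gamma$.

Let $K$ be a Killing field of $g$. By~\eqref{close} and~\eqref{mod}, $g-\eta=O(\ep/\rho)$ for $5\ep\leq\rho\leq10$. Since $K$ preserves the connection, its Cartesian components satisfy
\begin{equation}\label{K2}
|\partial^2K|\leq C\ep\big(\rho^{-3}|K|+\rho^{-2}|\partial K|\big)
\end{equation}
in this region. Fix a point of the connected set $S:=\{|t|\leq1,\ 2\leq|X|\leq7\}$; note that $\Gamma$ lies in the unit ball. Let $A$ be the Killing field of $\eta$ that agrees with $K$ at this point and whose derivative is the $\eta$-antisymmetric part of $\partial K$ there. Fix a norm $\|\cdot\|$ on the Killing fields of $\eta$. The Killing equation and~\eqref{K2} give
\begin{equation}\label{KS}
\|K-A\|_{C^1(S)}\leq C\ep\|A\|.
\end{equation}
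In particular, $K=0$ if $A=0$.

On the cylinder $Y:=[-1,1]\times\Gamma$ we write $A=a\,\partial_t+b\,\xi+A^\perp$, with $A^\perp$ normal to $Y$. The map $K\mapsto A$ is linear and fixes the fields in the statement. After subtracting such a field from $K$, we may assume that $a$ and $b$ have zero mean on $\{0\}\times\Gamma$ and that the $\zeta'\zeta'$ block of the matrix $\partial A$ vanishes. We must show that $A=0$. Suppose it is not, and let $|\cdot|_Y$ denote the supremum of the Euclidean norm on $Y$.

\smallskip
\emph{Step 1.} We claim that
\begin{equation}\label{Korn}
s\|A\|\leq C|A|_Y,\qquad|A|_Y\leq C|A^\perp|_Y.
\end{equation}
On $Y$ we have $\zeta_j=R_je^{ip_j\sigma}$, with $R_j\geq s$ and distinct frequencies. Taking Fourier coefficients, we bound the constant part of $A$ and its derivatives in $t$ and $\zeta$ by $C|A|_Y/s$. The other entries of $\partial A$ are determined by antisymmetry and our normalization. This proves the first inequality.

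The Killing equation along $Y$ gives $v^2\partial_\sigma b=\langle A^\perp,\partial_\sigma^2e^{\sigma\xi}R\rangle$ and $v^2\partial_tb=\partial_\sigma a$. By the second identity $b$ has zero mean for every $t$, so the first yields $|b|_Y\leq C|A^\perp|_Y$. As $b$ is affine in $t$, the same bound holds for $\partial_tb$, hence for $\partial_\sigma a$ and for $a$. This proves~\eqref{Korn}.

\smallskip
\emph{Step 2.} Fix $(t,X_0)\in Y$. Almost every hyperplane through $X_0$ meets $\Gamma$ in at most $2\max_jp_j$ points. By Crofton's formula, the radial projection of $\Gamma\setminus\{X_0\}$ from $X_0$ is a curve of bounded length in $\Sp^n$. Removing a small neighborhood of this curve, we get a set $\mathcal O\subset\Sp^n$ of at least half the total measure such that
\[
\rho(X_0+l\omega)\geq cl\qquad\text{for all }\omega\in\mathcal O,\ l>0.
\]
Let $\Lambda$ be a large number, on which the constants $C$ below do not depend. For $\omega\in\mathcal O$, consider the segment $\{(t,X_0+l\omega):\Lambda\ep\leq l\leq5\}$, which ends in $S$. Along it, $|A|+l|\partial A|\leq C|A|_Y(1+l/s)$ by~\eqref{Korn}. Let $\Theta$ be the maximum on the segment of
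\[
\frac{|K-A|+l\,|\partial(K-A)|}{|A|_Y(1+l/s)}.
\]
By~\eqref{K2}, $|\partial^2(K-A)|\leq C\ep(1+\Theta)|A|_Y(l^{-3}+l^{-2}s^{-1})$. Integrating twice from $l=5$ and using~\eqref{KS}, we get
\[
|K-A|+l\,|\partial(K-A)|\leq C(1+\Theta)|A|_Y\Big(\frac\ep l+\frac{\ep|\log\ep|}s\Big).
\]
Thus $\Theta\leq1$ if $\Lambda$ is large and $\ep$ is small. Since $\Lambda\ep\|A\|=o(1)|A|_Y$, we conclude that
\begin{equation}\label{near}
|K(t,X_0+\Lambda\ep\omega)-A(t,X_0)|\leq\big(C\Lambda^{-1}+o(1)\big)|A|_Y.
\end{equation}

\smallskip
\emph{Step 3.} The field $K$ annihilates the Kretschmann scalar $R_{abcd}R^{abcd}$ of $g$. On the region $\{c\Lambda\ep\leq\rho\leq\Lambda\ep\}$, the rescaled metric is $o(1)$-close in $C^3$ to the black string, whose Kretschmann scalar is a nonzero multiple of $\varrho^{-2n}$. Hence $dr(K)=o(1)|K|$ there. At the point $(t,X_0+\Lambda\ep\omega)$, the Euclidean gradient of $r$ is $\omega^\perp/|\omega^\perp|+o(1)$, where $\omega^\perp$ is the component of $\omega$ normal to $\Gamma$ at $X_0$ and $|\omega^\perp|\geq c$. By~\eqref{near},
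\[
|\langle A^\perp(t,X_0),\omega\rangle|\leq\big(C\Lambda^{-1}+o(1)\big)|A|_Y\qquad\text{for all }\omega\in\mathcal O.
\]
As $\mathcal O$ has at least half the measure of the sphere, the same bound holds for $|A^\perp(t,X_0)|$, with a larger constant. The point $(t,X_0)\in Y$ was arbitrary, so~\eqref{Korn} gives $|A|_Y\leq(C\Lambda^{-1}+o(1))|A|_Y$. Choosing first $\Lambda$ large and then $\ep$ small, we get $|A|_Y=0$. Then $A=0$ by~\eqref{Korn}, which is a contradiction.
\end{proof}

\end{document}
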